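\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\frA}{{\mathfrak A}}
\newcommand{\veps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
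\newtheorem*{remarks}{Remarks}
\newtheorem*{definition}{Definition}

\begin{document}
\title[Nevai Classes on Convex Bodies]{The Nevai and Ces\`aro--Nevai Classes\\ on Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the block Jacobi parameters of polynomials in $d$ variables orthogonal on an arbitrary convex body $K\subset\bbR^d$. If the density of the measure is positive a.e., the parameters converge, in normalized trace, to a limit that depends only on $K$ and is built from maximal inscribed ellipses. If the measure is merely regular, they converge to the same limit in the Ces\`aro sense. For $d=1$, these are theorems of Rakhmanov and of Simon. A strong Szeg\H{o} theorem and a central limit theorem follow.
\end{abstract}

\maketitle

\section{Introduction and Background} \label{s1}

Two theorems describe the Jacobi parameters of a general measure $d\mu=w\,dx+d\mu_{\rm s}$ with support $[-2,2]$. Rakhmanov \cite{Rakh} proved that if $w>0$ a.e., then
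\begin{equation} \label{1.1}
\abs{a_n-1}+\abs{b_n}\to 0
\end{equation}
that is, $\mu$ is in the Nevai class. Simon \cite{CN} proved that if $\mu$ is regular in the sense of Ullman--Stahl--Totik, then it is in the Ces\`aro--Nevai class:
\begin{equation} \label{1.2}
\frac1N\sum_{n=1}^N\bigl(\abs{a_n-1}+\abs{b_n}\bigr)\to 0
\end{equation}
Both results have been carried over to other subsets of $\bbR$ and to matrix parameters of a fixed size. For the first, see \cite{Den,DKS,Rem}. For the second, see \cite{CN} and the work of Kr\"uger \cite{Kr} and Eichinger--Luki\'c--Young \cite{ELY}, which settled the finite gap conjecture of \cite{CN}. In this paper we prove both theorems in several variables, with the interval replaced by any convex body.

Let $K\subset\bbR^d$ be compact and convex with nonempty interior $K^\circ$. Let $\mu$ be a probability measure on $K$ that is not carried by an algebraic hypersurface. We write $\calP_n$ for the polynomials of total degree at most $n$, $P_n$ for the projection onto $\calP_n$ in $L^2(\mu)$, and
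\[
\Pi_n=P_n-P_{n-1} \qquad h_n=\tr\Pi_n=\binom{n+d-1}{d-1}
\]
Let $X=(X_1,\dots,X_d)$ be multiplication by the coordinates. The three term recurrence (see \cite[Ch.~3]{DX}) says that
\begin{equation} \label{1.3}
X=A+B+A^* \qquad A=\sum_n\Pi_{n+1}X\Pi_n \qquad B=\sum_n\Pi_nX\Pi_n
\end{equation}
The blocks of $A$ and $B$ are the Jacobi parameters. Their size grows, and as matrices they are defined only up to changes of orthonormal bases. We therefore look at the invariants
\begin{equation} \label{1.4}
\tau_n(F)=h_n^{-1}\tr(\Pi_nF)
\end{equation}
where $F$ is a polynomial in the $3d$ noncommuting variables $A_i,A_i^*,B_i$.

To describe the limit, call
\begin{equation} \label{1.5}
E(t)=ae^{it}+b+\bar ae^{-it} \qquad a\in\bbC^d,\quad b\in\bbR^d
\end{equation}
an \emph{ellipse}; segments and points are allowed. Let $\calE$ be the set of ellipses with $E(t)\in K$ for all $t$, and let $F(E)$ be the number obtained by putting $a,\bar a,b$ for $A,A^*,B$ in $F$. For $x\in K$ and $\xi\in\bbR^d$, set
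\begin{gather}
H(x,\xi)=\max\{\xi\cdot E'(0)\mid E\in\calE,\ E(0)=x\} \label{1.6} \\
\Omega=\{(x,\xi)\in K^\circ\times\bbR^d\mid H(x,\xi)\le 1\} \label{1.7}
\end{gather}
The set $\Omega$ has finite volume. We will see that for a.e.\ $p=(x,\xi)$, the maximum in \eqref{1.6} is attained at a single ellipse, $E_p$. Let $\nu_K$ be the distribution of $E_p$ when $p$ is uniformly distributed in $\Omega$.

\begin{definition}
We say that $\mu$ is in the Nevai class, $N(K)$, if for every $F$,
\begin{equation} \label{1.8}
\tau_n(F)\to\int F(E)\,d\nu_K(E)
\end{equation}
and in the Ces\`aro--Nevai class, $CN(K)$, if for every $F$,
\begin{equation} \label{1.9}
\frac1N\sum_{n=1}^N\,\biggl|\tau_n(F)-\int F(E)\,d\nu_K(E)\biggr|\to 0
\end{equation}
\end{definition}

\begin{theorem} \label{T1.1}
If $d\mu=w\,dx+d\mu_{\rm s}$ with $w>0$ a.e.\ on $K$, then $\mu\in N(K)$.
\end{theorem}

As is usual in several variables, we call $\mu$ \emph{regular} if it has the Bernstein--Markov property: uniformly in $q\in\calP_n$,
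\begin{equation} \label{1.10}
\sup_K\,\abs{q}\le e^{o(n)}\norm{q}_{L^2(\mu)}
\end{equation}
On an interval, this is the regularity of \cite{StT}. A regular measure may be singular, or even pure point.

\begin{theorem} \label{T1.2}
If $\mu$ is regular, then $\mu\in CN(K)$.
\end{theorem}

\begin{remarks}
1. For $K=[-2,2]$, $\nu_K$ lives on the ellipses $2\cos(t+\phi)$, so \eqref{1.8} and \eqref{1.9} reduce to \eqref{1.1} and \eqref{1.2}. Unlike \cite{Den,CN}, we do not allow mass outside $K$.

\smallskip
2. For the cube $[-1,1]^d$, the coordinates of $E(t)$ are $\cos(t+\phi_i)$ with independent uniform phases. For the unit ball, $E$ is the projection to $\bbR^d$ of a random great circle of the unit sphere in $\bbR^{d+1}$.

\smallskip
3. The limit is commutative. Thus \eqref{1.8} implies that $[A_i,A_j^*]\Pi_n$, $[A_i,B_j]\Pi_n$, and $[B_i,B_j]\Pi_n$ have Hilbert--Schmidt norms $o(h_n^{1/2})$.

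\smallskip
4. Under $\nu_K$, the distribution of $E(0)$ is $\rho_K$, the equilibrium measure of pluripotential theory. So \eqref{1.8} implies that $h_n^{-1}\Pi_n(x,x)\,d\mu\to d\rho_K$ weakly. The corresponding fact for the normalized kernel of $P_n$ is due to Berman--Boucksom--Witt Nystr\"om \cite{BBW}.
\end{remarks}

Here is an application. For real $f\in C^1(K)$, let $\hat f_E(k)$ be the Fourier coefficients of $t\mapsto f(E(t))$ and put
\begin{equation} \label{1.11}
\sigma_K^2(f)=\int\sum_{k=1}^\infty k\,\abs{\hat f_E(k)}^2\,d\nu_K(E)
\end{equation}
Let $L_n(f)$ be the sum of $f$ over the points of the orthogonal polynomial ensemble, that is, the determinantal process given by $P_n$.

\begin{theorem} \label{T1.3}
Let $f\in C^1(K)$ be real and $w>0$ a.e.\ on $K$. Then, with the determinant taken on $\calP_n$,
\begin{equation} \label{1.12}
h_n^{-1}\bigl[\log\det(P_ne^fP_n)-\tr(P_nf)\bigr]\to\tfrac12\,\sigma_K^2(f)
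\end{equation}
Moreover, $h_n^{-1/2}[L_n(f)-\tr(P_nf)]$ converges in distribution to a centered Gaussian of variance $\sigma_K^2(f)$. If $\mu$ is only assumed regular, both statements hold along a set of $n$ of density one.
\end{theorem}

Work on general measures in several variables has mostly concerned the leading behavior of the kernel of $P_n$; see \cite{BBW} and Kro\'o--Lubinsky \cite{KL}. The earlier result closest to ours is that of Bardenet--Hardy \cite{BH}. Building on Breuer--Duits \cite{BD}, they proved a central limit theorem on the cube, for a different ordering of the monomials, by comparison with product measures. On a general convex body there is no explicit model to compare with. As far as we know, our theorems are new even for Lebesgue measure on a general convex polygon. Formula \eqref{1.12} has the form found by Guillemin--Okikiolu \cite{GO} for Zoll manifolds, with ellipses in place of closed geodesics.

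The ellipses themselves are well known. Sarantopoulos \cite{Sar} used them for Bernstein inequalities. Their complexifications are the curves on which the extremal function of $K$ is harmonic; see Lundin \cite{Lun}, Burns--Levenberg--Ma'u \cite{BLM}, and \cite{BLMR}.

Sections~\ref{s2} and \ref{s3} contain the convex geometry and two rigidity results. Theorem~\ref{T1.1} is proven in Sections~\ref{s4} and \ref{s5}. The idea is that a positive density forces generalized eigenfunctions to carry the largest current that convexity allows, and that this can happen only along an ellipse $E_p$. Theorem~\ref{T1.2} is proven in Section~\ref{s6} by splitting the blocks into scalar chains, and Theorem~\ref{T1.3} in Section~\ref{s7}.

\section{Inscribed Ellipses} \label{s2}

The set $\calE$ is compact and convex. So $H(\cdot,\xi)$ is concave, and $H(x,\cdot)$ is a norm when $x\in K^\circ$. We need one fact from pluripotential theory. By Burns--Levenberg--Ma'u--R\'ev\'esz \cite{BLMR}, the probability measure $\rho_K$ has no mass on $\partial K$, and its density on $K^\circ$ is $d!\,(2\pi)^{-d}\abs{\{\xi\mid H(x,\xi)\le1\}}$. Hence
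\begin{equation} \label{2.1}
\abs{\Omega}=(2\pi)^d/d!
\end{equation}

\begin{definition}
Let $E\in\calE$. A \emph{frame} for $E$ consists of $r\le 3d+1$ nonzero affine functions $\lambda_j$ and times $t_j$, distinct mod $2\pi$, with
\[
\lambda_j\ge0\text{ on }K \qquad \sum_{j=1}^r\lambda_j=1 \qquad \lambda_j(E(t_j))=0
\]
\end{definition}

Suppose $E$ has a frame and $x=E(0)\in K^\circ$. Then $\lambda_j(x)>0$, so we can take $t_j\in(0,2\pi)$. Since the zero of $\lambda_j(E(t))$ at $t_j$ is double,
\begin{equation} \label{2.2}
\lambda_j(E(t))=\beta_j(1-\cos(t-t_j)) \qquad \sum_j\beta_j=1 \qquad \sum_j\beta_je^{it_j}=0
\end{equation}
with $\beta_j>0$. Put
\[
\xi_*=-\sum_j\cot(t_j/2)\,\nabla\lambda_j \qquad \eta_*=\sum_j\frac{\nabla\lambda_j}{1-\cos t_j}
\]
Every ellipse obeys $\tilde E(t)=\tilde E(0)+\tilde E'(0)\sin t+\tilde E''(0)(1-\cos t)$. As $\sum_j\nabla\lambda_j=0$, we get
\begin{equation} \label{2.3}
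\sum_j\frac{\lambda_j(\tilde E(t_j))}{1-\cos t_j}=1+\eta_*\cdot(\tilde E(0)-x)-\xi_*\cdot\tilde E'(0)
\end{equation}
In particular, $\xi_*\cdot E'(0)=1$.

\begin{proposition} \label{P2.1}
For a.e.\ $p=(x,\xi)\in K^\circ\times\bbR^d$, the maximizer $E_p$ in \eqref{1.6} is unique. It has a frame with $\xi_*=\xi/H(p)$ such that $\tilde E\mapsto\tilde E(0)$ is one-to-one on
\begin{equation} \label{2.4}
\calE_0=\{\tilde E\in\calE\mid\lambda_j(\tilde E(t_j))=0\text{ for all }j\}
\end{equation}
\end{proposition}

We call such $p$ \emph{generic}. This property and $E_p$ are unchanged if $\xi$ is multiplied by a positive number.

\begin{proof}
Relate $(x,\xi)$ to $(-\eta,v)$ if the functional $\xi\cdot E'(0)-\eta\cdot E(0)$ has a maximizer on $\calE$ with $E(0)=x$ and $E'(0)=v$. For two such pairs, adding the two maximality inequalities gives
\[
(\xi-\tilde\xi)\cdot(v-\tilde v)-(\eta-\tilde\eta)\cdot(x-\tilde x)\ge0
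\]
So the relation is monotone and has a maximal monotone extension, $T$. Given $p\in K^\circ\times\bbR^d$, let $\eta$ be a supergradient of $H(\cdot,\xi)$ at $x$. Then
\[
g(\tilde E)=H(p)+\eta\cdot(\tilde E(0)-x)-\xi\cdot\tilde E'(0)
\]
is nonnegative on $\calE$. Its zero set, $\calE_0$, is a face of $\calE$ which contains every maximizer $E$ of \eqref{1.6}. In particular, $p$ is in the domain of $T$.

Mignot's theorem \cite{Mig} says that at a.e.\ interior point $p$ of its domain, $T(p)$ is a single point $q$, and there is a linear map $M$ with $\tilde q-q-M(\tilde p-p)=o(\abs{\tilde p-p})$ for $\tilde q\in T(\tilde p)$. Fix such a $p$ with $\xi\ne0$. Applying this along the segment from $E$ to $\tilde E\in\calE_0$, we find a matrix $M_0$ with
\begin{equation} \label{2.5}
\tilde E'(0)-E'(0)=M_0(\tilde E(0)-x) \qquad\text{for all }\tilde E\in\calE_0
\end{equation}

Suppose $E_\pm\in\calE_0$ have the same value at $0$. After averaging both with $E$, we may assume this value is in $K^\circ$. By \eqref{2.5}, $E_\pm=E_0\pm u(1-\cos t)$ for some $E_0\in\calE_0$ and $u\in\bbR^d$. Then $E_0\pm\veps u\sin t\in\calE$ for small $\veps$. Indeed, near $t=0$, $E_0(t)$ is in $K^\circ$, and elsewhere $\veps\abs{\sin t}\le1-\cos t$. These two ellipses lie in the face $\calE_0$, so \eqref{2.5} forces $u=0$. Thus $\tilde E\mapsto\tilde E(0)$ is one-to-one on $\calE_0$, and $E$ is unique.

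It remains to find the frame. Consider the functions $\tilde E\mapsto\lambda(\tilde E(t))$ with $\lambda$ affine, $\lambda\ge0$ on $K$, and $\lambda(x)=1$. They cut out $\calE$, include the constant $1$, and form a compact subset of a hyperplane that misses $0$. By separation and Carath\'eodory's theorem,
\[
g(\tilde E)=\sum_{j=1}^r\tilde\lambda_j(\tilde E(t_j))
\]
with $r\le3d+1$, distinct $t_j$, and nonzero $\tilde\lambda_j\ge0$ on $K$. Each term vanishes at $E$, so $t_j\ne0$. Since $g$ does not depend on $\tilde E''(0)$, the sum $\sum_j(1-\cos t_j)\tilde\lambda_j$ is a positive constant, $c$. Then $\lambda_j=c^{-1}(1-\cos t_j)\tilde\lambda_j$ is a frame and \eqref{2.4} holds. Comparing $g$ with \eqref{2.3}, we see that $c=H(p)$ and $\xi=c\,\xi_*$.
\end{proof}

Let $\calL$ be the image of the uniform probability measure on $\Omega$ under $(x,\xi)\mapsto(x,\xi/H(x,\xi))$. Then $\calL$-a.e.\ $p$ is generic, and $\nu_K$ is the distribution of $E_p$ under $\calL$. At generic points, $\nabla_\xi H(p)=E_p'(0)$. So polar coordinates in $\xi$ give, in the sense of distributions,
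\begin{equation} \label{2.6}
-\nabla_\xi\mathbf 1_\Omega=d\,\abs{\Omega}\,E_p'(0)\,\calL
\end{equation}

We will also use the set of leading coefficients
\begin{equation} \label{2.7}
R=\{a\in\bbC^d\mid(a,b)\in\calE\text{ for some }b\}
\end{equation}
It is a compact convex neighborhood of $0$, invariant under $a\mapsto e^{it}a$. A point $a\in R$ is \emph{complex extreme} if there is no $u\ne0$ with $a+zu\in R$ for all complex $\abs z\le1$. Such an $a$ lies in $\partial R$ and belongs to just one ellipse in $\calE$, which we denote by $E^a$. For if $(a,b\pm u)\in\calE$, then $(a+zu/2,b)\in\calE$ for all $\abs z\le1$.

\section{States} \lb{s3}

Let $\frA$ be the unital $C^*$-algebra generated by the $A_i$ and $B_i$. Give $A,B,A^*$ the degrees $1,0,-1$. Conjugation by $\sum_ne^{int}\Pi_n$ multiplies a word of degree $k$ by $e^{ikt}$. We denote the image of $F$ by $F(t)$, so that
\[
X(t)=Ae^{it}+B+A^*e^{-it}
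\]
For each $t$, the $X_i(t)$ commute and have joint spectrum in $K$. It follows that the $A_i$ commute, and that for any state $\omega$ on $\frA$, the ellipse $\omega(X(t))$ is in $\calE$.

We give two conditions under which $\omega$ is evaluation at an ellipse $E$. In both proofs, we work in the GNS representation, where $\omega(F)=\jap{\varphi,F\varphi}$; inner products are antilinear in the first factor. It suffices to prove that $X(t)\varphi=E(t)\varphi$ for all $t$, since $\varphi$ is then a joint eigenvector of $A$, $A^*$, and $B$.

\begin{proposition} \label{P3.1}
Let $p=(x,\xi)$ be generic. If
\[
\omega(\abs{X-x}^2)=0 \qquad \omega(X'(0))=E_p'(0)
\]
then $\omega(F)=F(E_p)$ for all $F$.
\end{proposition}

\begin{proof}
Write $E=E_p$, take the frame of Proposition~\ref{P2.1}, and set
\begin{equation} \label{3.1}
\Lambda_j(t)=\lambda_j(X(t))\ge0 \qquad \Delta_j(t)=\Lambda_j(t)-\lambda_j(E(t))
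\end{equation}
Let $\calN=\bigcap_j\ker\Lambda_j(t_j)$. Applying \eqref{2.3} to $\omega(X(t))$, we see that $\varphi\in\calN$ and that this ellipse is in $\calE_0$. So it equals $E$.

For $j\ne l$, $\omega(\Lambda_j(t)\Lambda_l(t))$ is a nonnegative trigonometric polynomial of degree at most $2$. It has double zeros at $t_j$ and $t_l$, and it equals $\lambda_j(x)\lambda_l(x)$ at $0$. These five conditions determine it, so it is $\lambda_j(E(t))\lambda_l(E(t))$. Summing over $l\ne j$ gives $\omega(\Lambda_j(t)^2)=\lambda_j(E(t))^2$, that is,
\begin{equation} \label{3.2}
\Delta_j(t)\varphi=0
\end{equation}

The $\nabla\lambda_j$ need not span $\bbR^d$, so more is needed. Fix $u\in\bbR^d$ and a time $s$ different from the $t_j$. Let $Y(t)=u\cdot(X(t)-E(t))$ and $\chi=Y(s)\varphi$. By \eqref{3.2} and commutativity, $\Delta_j(t)Y(t)\varphi=0$ for all $t$. This identity and its derivative at $s$ give
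\[
\Delta_j(s)\chi=0 \qquad \jap{\chi,\Delta_j'(s)\chi}=-\jap{\chi,\Delta_j(s)Y'(s)\varphi}=0
\]
Hence $\jap{\chi,\Delta_j(t)\chi}=\kappa_j(1-\cos(t-s))$ for some constants $\kappa_j$. Taking $t=t_j$ shows that $\kappa_j\ge0$. Since $\sum_j\Delta_j=0$, all $\kappa_j$ vanish, and so $\chi\in\calN$.

The affine map $\tilde E\mapsto\tilde E(0)$ is one-to-one on the convex set $\calE_0$. So there is $u'\in\bbR^d$ with
\[
u\cdot(\tilde E(s)-E(s))=u'\cdot(\tilde E(0)-x) \qquad\text{for all }\tilde E\in\calE_0
\]
For each unit vector $f\in\calN$, the ellipse $\jap{f,X(t)f}$ is in $\calE_0$. Therefore the quadratic form of $W=Y(s)-u'\cdot(X-x)$ vanishes on $\calN$. But $W\varphi=\chi$, so by polarization, $\norm\chi^2=\jap{\chi,W\varphi}=0$.
\end{proof}

\begin{proposition} \label{P3.2}
Let $a$ be a complex extreme point of $R$. If
\[
\omega(A_i)=a_i \qquad \omega(A_iA_j)=a_ia_j
\]
for all $i,j$, then $\omega(F)=F(E^a)$ for all $F$.
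\end{proposition}

\begin{proof}
Let $\calN$ be the closed subspace generated from $\varphi$ by the $A_i$ and $A_i^*$. Let $V$ be the space of linear forms $\ell$ on $\bbC^d$ with $\ell(A-a)=0$ on $\calN$, and $V^\perp\subset\bbC^d$ its annihilator. For unit vectors $f\in\calN$, we have $\jap{f,Af}\in R\cap(a+V^\perp)$.

Suppose $V^\perp\ne0$. As $a$ is complex extreme, it is not an interior point of this convex set relative to $a+V^\perp$. So there is $\ell\notin V$ for which $T=\ell(A-a)$ obeys $T+T^*\le0$ on $\calN$. Since $\jap{\varphi,T\varphi}=0$, we get $T^*\varphi=-T\varphi$, and thus
\[
\norm{T\varphi}^2=-\jap{\varphi,T^2\varphi}=0
\]
On $\calN$, $T+T^*\le0$ implies $\ker T=\ker T^*$. This kernel contains $\varphi$. It is invariant under the $A_i$, which commute with $T$, and under the $A_i^*$, which commute with $T^*$. So it is all of $\calN$, contradicting $\ell\notin V$.

Thus $A\varphi=a\varphi$ and $A^*\varphi=\bar a\varphi$. Let $b=\omega(B)$ and $E=(a,b)$. Then $(X(t)-E(t))\varphi=(B-b)\varphi$. So the spectral measure, $\sigma_t$, of $X(t)$ in $\varphi$ has mean $E(t)$ and a covariance matrix, $Q$, that does not depend on $t$. If $\abs u\le1/\diam K$, then $[1+u\cdot(y-E(t))]\,d\sigma_t(y)$ is a probability measure on $K$ with mean $E(t)+Qu$. Hence $(a,b+Qu)\in\calE$ for all small $u$. By the uniqueness of $E^a$, $Q=0$, so $B\varphi=b\varphi$.
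\end{proof}

\section{Wave Packets} \label{s4}

In this section and the next, $w>0$ a.e.\ on $K$. We begin by showing that, with frequencies measured in units of $n$, $\calP_n$ fills the region $\Omega$ of phase space. For $p=(x,\xi)\in\bbR^{2d}$, let
\[
g_p(y)=n^{d/4}g(\sqrt n\,(y-x))\,e^{in\xi\cdot y} \qquad g(z)=\pi^{-d/4}e^{-\abs z^2/2}
\]
and $d_np=(n/2\pi)^d\,dx\,d\xi$. These are the usual coherent states. By the Plancherel theorem,
\begin{equation} \label{4.1}
\int\abs{\jap{g_p,f}}^2\,d_np=\norm g^2\norm f^2
\end{equation}
and this holds with any $g\in L^2(\bbR^d)$. Let $U\colon L^2(\bbR^d)\to L^2(\mu)$ send $f$ to the function equal to $f/\sqrt w$ Lebesgue a.e.\ on $K$ and to $0$ a.e.\ for $\mu_{\rm s}$. It is a contraction that commutes with multiplication by the coordinates.

\begin{proposition} \label{P4.1}
For each $k\in\bbZ$, the functions $u_{n,k}(p)=\norm{P_{n+k}Ug_p}^2$ converge to $\mathbf 1_\Omega$ in $L^1(\bbR^{2d})$ as $n\to\infty$.
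\end{proposition}

\begin{proof}
We have $0\le u_{n,k}\le1$, and by \eqref{4.1} and \eqref{2.1},
\[
\int u_{n,k}\,dx\,d\xi\le(2\pi/n)^d\dim\calP_{n+k}\to\abs\Omega
\]
So it suffices to prove that $u_{n,k}\to1$ a.e.\ on $\Omega$. Fix a generic $p$ with $s=H(p)\in(0,1)$. We may assume that $x$ is a Lebesgue point of $w$, that $w(x)>0$, and that $\mu_{\rm s}$ has derivative $0$ at $x$.

With the frame of Proposition~\ref{P2.1}, define for $y\in K$
\[
\Phi(y)=\sum_j\zeta_j\sqrt{\lambda_j(y)} \qquad \zeta_j=\sqrt{2\beta_j}\,\bigl(\sin\tfrac{t_j}2-i\cos\tfrac{t_j}2\bigr)
\]
By \eqref{2.2}, $\Real\zeta$ and $\Ima\zeta$ are orthonormal vectors in $\bbR^r$. Since $\sum_j\lambda_j=1$, we have $\abs\Phi\le1$, and this remains true if the signs of some square roots are changed. Also, $\sqrt{\lambda_j(x)}=\Real\zeta_j$, so
\begin{equation} \label{4.2}
\Phi(x)=1 \qquad \nabla\Phi(x)=\tfrac12\sum_j\bigl(1-i\cot\tfrac{t_j}2\bigr)\nabla\lambda_j=\frac{i\xi}{2s}
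\end{equation}

For $S\subset\{1,\dots,r\}$, let $\pi_S=\prod_{j\in S}\sqrt{\lambda_j}$. Sorting terms by the parities of the exponents, write $\Phi^{2m}=\sum_S\pi_Sq_S$ with $q_S\in\calP_m$. Averaging over sign changes shows that $\abs{\pi_Sq_S}\le1$ on $K$. Therefore the polynomials
\[
\Psi_m=\sum_S\frac{\pi_S^2\,q_S}{\pi_S(x)}\in\calP_{m+r}
\]
are uniformly bounded on $K$, and $\Psi_m(y)-\Phi(y)^{2m}\to0$ as $y\to x$, uniformly in $m$.

Take $m=\lfloor sn\rfloor$, a $\delta>0$ with $s+2\delta<1$, and any polynomial $Q$. Then
\[
f_n(y)=\frac{n^{d/4}e^{in\xi\cdot x}}{\sqrt{w(x)}}\,\Psi_m(y)\,Q(\sqrt n\,(y-x))\biggl(1-\frac{\abs{y-x}^2}{(\diam K)^2}\biggr)^{\lfloor\delta n\rfloor}
\]
is in $\calP_{n+k}$ for large $n$. Put $y=x+z/\sqrt n$. By \eqref{4.2} and Taylor's theorem,
\[
\sqrt{w(x)}\,n^{-d/4}e^{-in\xi\cdot y}f_n(y)\to Q(z)e^{-\Gamma(z)}
\]
locally uniformly in $z$. Here $\Gamma$ is a complex quadratic form with positive definite real part, and it does not depend on $Q$. For $y\in K$, the left side is bounded by $Ce^{-c\abs z^2}$. By the choice of $x$,
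\[
\norm{f_n-Ug_p}_{L^2(\mu)}\to\norm{Qe^{-\Gamma}-g}_{L^2(\bbR^d)}
\]
and $\norm{Ug_p}\to1$. The functions $Qe^{-\Gamma}$ are dense in $L^2(\bbR^d)$, so $u_{n,k}(p)\to1$.
\end{proof}

\section{Rakhmanov's Theorem on $K$} \label{s5}

We first pass to a limit as $n\to\infty$. This is a version of the right limits of Last--Simon \cite{LS}, localized in phase space. For vectors $\psi_k$ and numbers $c_k$, $k\in\bbZ$, we write $c\psi=\sum_kc_k\psi_k$.

\begin{proposition} \label{P5.1}
Every sequence of $n$'s tending to $\infty$ has a subsequence along which $\tau^{(k)}(F)=\lim\tau_{n+k}(F)$ exists for all $k$ and $F$, and the following holds. For $\calL$-a.e.\ $p=(x,\xi)$, there are a representation of $\frA$ on a Hilbert space $\bigoplus_{k\in\bbZ}\calH_k$, in which words of degree $j$ map $\calH_k$ to $\calH_{k+j}$, and vectors $\psi_k\in\calH_k$, with $\jap{\psi_k,F\psi_l}$ measurable in $p$, so that
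\begin{gather}
A\psi_{k-1}+B\psi_k+A^*\psi_{k+1}=x\psi_k \label{5.1} \\
2\Real\jap{\psi_{k+1},iA\psi_k}=E_p'(0) \label{5.2}
\end{gather}
Moreover, for each real $c\in\ell^2(\bbZ)$,
\begin{equation} \label{5.3}
F\mapsto\sum_kc_k^2\,\tau^{(k)}(F)-\int\jap{c\psi,Fc\psi}\,d\calL
\end{equation}
is a positive functional on $\frA$.
\end{proposition}

\begin{proof}
For a finite rank operator $T$ on $L^2(\mu)$, define a measure on $\bbR^{2d}$ by
\[
[T]_n=h_n^{-1}\jap{Ug_p,TUg_p}\,d_np
\]
By \eqref{4.1}, its total variation is at most $\norm T_1/h_n$, and it is positive if $T$ is. Pick a subsequence along which $\tau_{n+k}(F)$ converges and $[\Pi_{n+k}F\Pi_{n+l}]_n$ converges vaguely, for all $k,l$ and all words $F$. Let $\omega_{kl}(F)(p)$ be the density of the part of the limit measure that is absolutely continuous with respect to $\calL$. Extend $\omega_{kl}$ linearly in $F$.

If a polynomial $T$ is a nonnegative operator on $L^2(\mu)$, then for any finite family of polynomials $F_k$,
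\[
\sum_{k,l}\omega_{kl}(F_k^*TF_l)(p)\ge0
\]
for a.e.\ $p$. By rational approximation of the coefficients, one null set serves for all $T$ and $F_k$. So $\jap{F\psi_k,\tilde F\psi_l}=\omega_{kl}(F^*\tilde F)(p)$ defines a semidefinite inner product on formal sums $\sum F_k\psi_k$, and left multiplication defines a representation of $\frA$ on the associated Hilbert space. Let $\calH_k$ be the closed span of the $F\psi_l$ with $F$ of degree $k-l$. These spaces are orthogonal because the ranges of the $\Pi_n$ are.

Let $c$ have finite support, $C=\sum c_k\Pi_{n+k}$, and $F\ge0$. The mass of $[CFC]_n$ is at most $h_n^{-1}\tr(CFC)$. This proves that \eqref{5.3} is positive. In particular, $\int\norm{\psi_k}^2\,d\calL\le1$, which lets us pass to $c\in\ell^2$.

Next, let $F$ have degree $k-l$. The inner product of $F\psi_l$ with the difference of the two sides of \eqref{5.1} is the density obtained from the measures
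\[
h_n^{-1}\jap{Ug_p,\Pi_{n+l}F^*(X-x)Ug_p}\,d_np
\]
By \eqref{4.1}, applied to $g(z)$ and to $z_ig(z)$, these have total variation $O(n^{-1/2})$. This proves \eqref{5.1}.

Finally, $i\Pi_{n+k+1}A\Pi_{n+k}$ plus its adjoint is $T=-i(P_{n+k}X-XP_{n+k})$. Since $\nabla_\xi g_p(y)=iny\,g_p(y)$, we have
\[
[T]_n=-\frac{n^{d-1}}{(2\pi)^dh_n}\,\nabla_\xi u_{n,k}\,dx\,d\xi
\]
By Proposition~\ref{P4.1}, \eqref{2.1}, and \eqref{2.6}, this converges to $E_p'(0)\,\calL$ as a distribution. This proves \eqref{5.2}.
\end{proof}

Fix such a subsequence. Let $m_k=\norm{\psi_k}^2$, and for $M=1,2,\dots$, put
\[
c_k=e^{-\abs k/M} \qquad \varphi_M=c\psi \qquad Z_M=\sum_kc_k^2 \qquad S_M=\sum_kc_k^2(m_k-1)
\]
Then $Z_M/M\to1$, $\norm{\varphi_M}^2=Z_M+S_M$, and
\begin{equation} \label{5.4}
\int S_M\,d\calL\le0
\end{equation}
By \eqref{5.1} and \eqref{5.2},
\[
\norm{(X_i-x_i)\varphi_M}\le\frac CM\,\norm{\varphi_M} \qquad \jap{\varphi_M,X'(0)\varphi_M}=E_p'(0)\sum_kc_kc_{k+1}
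\]
We can therefore apply Proposition~\ref{P3.1} to weak-$*$ limits of the states given by $\varphi_M$. For a.e.\ $p$, along any sequence of $M$'s tending to $\infty$,
\begin{equation} \label{5.5}
S_M/Z_M\to0\ \Rightarrow\ Z_M^{-1}\jap{\varphi_M,F\varphi_M}\to F(E_p)\text{ for all }F
\end{equation}
This controls averages over $k$. The next two lemmas remove the averaging.

\begin{lemma} \label{L5.2}
The measure $\nu_K$ is invariant under time translations. For $\calL$-a.e.\ $p$, we have $m_k=1$ for all $k$.
\end{lemma}

\begin{proof}
Given any frame for $E_p$, let $\Lambda_j$ be as in \eqref{3.1}. Identity \eqref{2.3} is affine in $\tilde E$, so it applies to $X(t)$:
\begin{equation} \label{5.6}
G\equiv\sum_j\frac{\Lambda_j(t_j)}{1-\cos t_j}=1+\eta_*\cdot(X-x)-\xi_*\cdot X'(0)
\end{equation}
Thus $G\ge0$. By \eqref{5.1}, \eqref{5.2}, and $\xi_*\cdot E_p'(0)=1$, the real symmetric tridiagonal matrix $\Real\jap{\psi_k,G\psi_l}$ has row sums $m_k-1$. So for exponentially decaying real sequences $e$ and $f$,
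\begin{equation} \label{5.7}
\Real\jap{e\psi,Gf\psi}=\sum_k(m_k-1)e_kf_k+\sum_k\kappa_k(e_{k+1}-e_k)(f_{k+1}-f_k)
\end{equation}
where $\abs{\kappa_k}\le\norm G(m_k+m_{k+1})$.

Let $\vartheta(p)>0$ be the supremum, over all frames for $E_p$, of the distance from $\{t_j\}$ to $2\pi\bbZ$. It is $\calL$-measurable, since the sets $\{\vartheta>s\}$ are projections of Borel sets. Choose a frame with $\norm G\le C\vartheta^{-2}$. Here and below, constants $C$ do not depend on $p$ or $M$. Then \eqref{5.7} gives
\begin{equation} \label{5.8}
0\le\jap{\varphi_M,G\varphi_M}\le S_M+\veps_M(S_M+Z_M) \qquad \veps_M=\frac C{(M\vartheta)^2}
\end{equation}
so the negative part of $S_M$ obeys
\begin{equation} \label{5.9}
S_M^-\le Z_M\min(1,\veps_M)
\end{equation}

By \eqref{5.9} and \eqref{5.4}, $S_M/Z_M\to0$ in $L^1(\calL)$, and so a.e.\ along a subsequence. The positive functional \eqref{5.3} has norm $-\int S_M\,d\calL=o(Z_M)$. The functions $Z_M^{-1}\jap{\varphi_M,F\varphi_M}$ are uniformly integrable, so \eqref{5.5} shows that along this subsequence,
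\[
Z_M^{-1}\sum_kc_k^2\,\tau^{(k)}(F)\to\int F\,d\nu_K
\]
The left side vanishes for words of nonzero degree. Hence $\nu_K$ is invariant under time translations. Translating an ellipse translates the times of its frames, and a frame has at most $3d+1$ times. It follows that
\begin{equation} \label{5.10}
\calL(\vartheta<s)\le Cs
\end{equation}

By \eqref{5.9} and \eqref{5.10}, $\int S_M^-\,d\calL\le C$. More precisely, for $0<\delta<1$, the region where $M\vartheta\notin[\delta,1/\delta]$ contributes at most $C\delta$ to this integral. By \eqref{5.4} and Fatou's lemma,
\[
D\equiv\liminf_{M\to\infty}S_M^+\in L^1(\calL)
\]
Apply the Schwarz inequality for the form \eqref{5.7} with $e=c$, and let $M\to\infty$. Since $\veps_MZ_M\to0$, \eqref{5.8} yields
\begin{equation} \label{5.11}
\biggl|\sum_k(m_k-1)f_k\biggr|^2\le D\,\jap{f\psi,Gf\psi}
\end{equation}

Now fix $M$ and take $f_k=c_k^2$. If $S_M\le0$, then $\sum c_k^2m_k\le Z_M$, so \eqref{5.7} gives $\jap{f\psi,Gf\psi}\le C(1+\veps_M)M$. Thus $(S_M^-)^2\le C(1+\veps_M)MD$. By the Schwarz inequality and \eqref{5.10},
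\[
\int_{\delta\le M\vartheta\le1/\delta}S_M^-\,d\calL\le C_\delta\biggl(\int_{\vartheta\le1/(\delta M)}D\,d\calL\biggr)^{1/2}\to0
\]
As $\delta$ is arbitrary, $\int S_M^-\,d\calL\to0$. By \eqref{5.4}, $\int S_M^+\,d\calL\to0$, so $D=0$ a.e. Then \eqref{5.11} says that $m_k=1$.
\end{proof}

\begin{lemma} \label{L5.3}
For $\calL$-a.e.\ $p$, with $E_p=(a,b)$, we have for all $k$
\[
A\psi_k=a\psi_{k+1} \qquad B\psi_k=b\psi_k \qquad A^*\psi_k=\bar a\psi_{k-1}
\]
\end{lemma}

\begin{proof}
Fix $p$ and a frame for $E=E_p$. Constants may now depend on both. The $\psi_k$ are orthonormal and $S_M=0$, so the conclusion of \eqref{5.5} holds. For a polynomial $W$ in $A,A^*,B$, each component of $W\psi=\sum_kW\psi_k$ is a finite sum, and $\norm{W\varphi_M}\to0$ implies $W\psi=0$. By \eqref{5.7}, $\jap{\varphi_M,G\varphi_M}\to0$, so
\begin{equation} \label{5.12}
\Lambda_j(t_j)\psi=0
\end{equation}

We now repeat the proof of \eqref{3.2} with error terms. Let $W$ be a selfadjoint polynomial with $W\psi=0$. Then $w_{kl}=\jap{\psi_k,W\psi_l}$ is a bounded Hermitian band matrix whose row sums vanish. Therefore
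\begin{equation} \label{5.13}
\jap{\varphi_M,W\varphi_M}=-\tfrac12\sum_{k,l}(c_k-c_l)^2w_{kl}=O(1/M)
\end{equation}
For the same reason, $\gamma=-2\sum_{l\le m<k}\Ima w_{kl}$ does not depend on $m$, and
\begin{align}
\jap{\varphi_M,W'(0)\varphi_M}&=-2\sum_{k>l}(k-l)c_kc_l\Ima w_{kl} \notag \\
&=\gamma\sum_mc_mc_{m+1}+O(1/M) \label{5.14}
\end{align}
Here we used that for bounded $k-l$, the difference $(k-l)c_kc_l-\sum_{m=l}^{k-1}c_mc_{m+1}$ is $O(c_k^2/M^2)$, except when $l<0<k$, where it is $O(1/M)$.

For $f=\lambda_j\lambda_l$ with $j\ne l$, consider
\[
q_M(t)=\jap{\varphi_M,[f(X(t))-f(E(t))]\varphi_M}
\]
This is a trigonometric polynomial of degree at most $2$, and its coefficients are $o(M)$ by \eqref{5.5}. By \eqref{5.1}, \eqref{5.12}, and \eqref{5.13}, its values at $0,t_j,t_l$ are $O(1/M)$. Its derivatives at $t_j$ and $t_l$ have the form \eqref{5.14} and are $o(M)$. So $\gamma=0$ in both cases, and they too are $O(1/M)$. Hence $q_M=O(1/M)$. The same argument, using $0$ and $t_j$, applies to $f=\lambda_j$. Since $\lambda_j^2=\lambda_j-\sum_{l\ne j}\lambda_j\lambda_l$, we obtain $\norm{\Delta_j(t)\varphi_M}^2=O(1/M)$. Thus $\Delta_j(t)\psi=0$ for all $t$.

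Comparing Fourier coefficients in $t$, we see that the closed span, $\calH^0$, of the $\psi_k$ reduces $\lambda_1(X)$. On $\calH^0$, this operator is $\alpha S+\beta_1+\bar\alpha S^{-1}$, where $S$ is the shift and $\alpha\ne0$. For any polynomial $f$, the compression of $f(X)$ to $\calH^0$ is a band matrix commuting with this operator. Such a matrix is constant along diagonals. Indeed, commutation forces its outermost diagonal to be constant, and one can subtract a multiple of a power of $S$ and repeat. By \eqref{5.5},
\[
\jap{\psi_{k+j},f(X)\psi_k}=\hat f_E(j)
\]
Linear $f$ show that the projection of $X\psi_k$ onto $\calH^0$ is $a\psi_{k+1}+b\psi_k+\bar a\psi_{k-1}$. Taking $f(y)=\abs y^2$ shows that $\sum_i\norm{X_i\psi_k}^2=2\abs a^2+\abs b^2$. So $X\psi_k$ equals its projection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.1}]
Take $c_k=\delta_{k0}$ in \eqref{5.3}. By Lemma~\ref{L5.2}, this positive functional vanishes at $F=1$, so it is zero. By Lemma~\ref{L5.3}, for words of degree $0$,
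\[
\tau^{(0)}(F)=\int\jap{\psi_0,F\psi_0}\,d\calL=\int F\,d\nu_K
\]
For other words, both $\tau^{(0)}(F)$ and $\int F\,d\nu_K$ vanish. Every sequence of $n$'s has a subsequence for which this holds, so \eqref{1.8} follows.
\end{proof}

\section{Regular Measures} \label{s6}

We turn to Theorem~\ref{T1.2}, so $\mu$ is now regular. Let $\calF_n$ be the homogeneous polynomials of degree $n$. We identify $q\in\calF_n$ with $\Pi_nq=q(A)1$ and write $\norm q_\mu$ for the norm of this vector. Then $\calF_n$ is identified with the range of $\Pi_n$, and $A_i$ with multiplication by the $i$th variable. Let $\norm q_R=\sup_R\abs q$. The next lemma replaces the relation $(a_1\cdots a_n)^{1/n}\to1$.

\begin{lemma} \label{L6.1}
Uniformly in $q\in\calF_n$, $\norm q_\mu=e^{o(n)}\norm q_R$.
\end{lemma}

\begin{proof}
If $E=(a,b)\in\calE$, then $q(a)$ is the $n$th Fourier coefficient of $(\Pi_nq)(E(t))$. So \eqref{1.10} gives $\norm q_R\le e^{o(n)}\norm q_\mu$.

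Each character of the commutative unital Banach algebra generated by the $A_i$ extends to a state on $\frA$. So the joint spectrum of $A$ in this algebra lies in $R$. By the continuity of the holomorphic functional calculus, for each $\veps>0$,
\[
\norm q_\mu\le\norm{q(A)}\le C_\veps\sup_{(1+\veps)R}\abs q=C_\veps(1+\veps)^n\norm q_R \qedhere
\]
\end{proof}

Write $N=h_n$. For $a^1,\dots,a^N\in R$, let $V_n=\abs{\det(q_j(a^i))}$, where $q_j$ is an orthonormal basis of $\calF_n$. Suppose $V_n\ne0$. Then the evaluations at these points are linearly independent on $\calF_m$ for all $m\ge n$. Let
\begin{equation} \label{6.1}
\gamma_m^i=\max\{\abs{q(a^i)}\mid q\in\calF_m,\ \norm q_\mu=1,\ q(a^j)=0\text{ for }j<i\}
\end{equation}
and let $e_m^i$ be the maximizer with $e_m^i(a^i)>0$. For each $m$, the $e_m^i$ are orthonormal, and $V_n=\prod_i\gamma_n^i$.

By Lemma~\ref{L6.1}, $\gamma_m^i\le e^{o(m)}$ uniformly in the points, so $V_n\le e^{o(nN)}$. If the points maximize $V_n$, their Lagrange polynomials are bounded by $1$ on $R$. Then $\gamma_n^i\ge e^{-o(n)}$, so $V_n=e^{o(nN)}$. Call a sequence of configurations \emph{good} if $V_n=e^{o(nN)}$. By Lemma~\ref{L6.1}, this notion is the same for all regular $\mu$.

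\begin{lemma} \label{L6.2}
Every sequence of $n$'s tending to $\infty$ has a subsequence with good configurations for which $N^{-1}\sum_i\delta_{a^i}$ converges weakly to a measure, $\lambda$, carried by the complex extreme points of $R$.
\end{lemma}

\begin{proof}
Consider all weak limits that arise from good configurations along subsequences. By a diagonal argument, one of them, $\lambda$, maximizes $\int\abs a^2\,d\lambda$. For $\delta>0$, let $R_\delta$ be the compact set of $a$ for which there is a $u$ with $\abs u=\delta$ and $a+zu\in R$ for all $\abs z\le1$. We must show that $\lambda(R_\delta)=0$.

If not, there are $\veps_n\to0$ so that, for large $n$, at least $\frac12\lambda(R_\delta)N$ of the points are within $\veps_n$ of $R_\delta$. Replace each of these by $a^i+z_iu^i$, where $u^i$ is the vector belonging to a nearest point of $R_\delta$, and the $z_i$ are independent and uniform on the unit circle. Then divide all points by $1+C\veps_n$, so that they lie in $R$.

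Since $\log V_n$ is subharmonic in each $z_i$, its expectation is at least $-o(nN)$. It never exceeds $o(nN)$, so $(nN)^{-1}\log V_n\to0$ in probability. On the other hand, the bounded quantity $N^{-1}\sum\abs{a^i}^2$ has increased, in expectation, by at least $\frac12\lambda(R_\delta)\delta^2-o(1)$. Hence some choice of the $z_i$ gives good configurations whose limit has a larger second moment than $\lambda$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.2}]
As $\nu_K$ is invariant under time translations, we may suppose that $F$ has degree $0$. Take a subsequence and configurations as in Lemma~\ref{L6.2}. Fix $\delta\in(0,1)$ and let $M=\lfloor\delta n\rfloor$.

First consider indices $i=i(n)$ with
\begin{equation} \label{6.2}
\gamma_n^i\ge e^{-o(n)} \qquad a^i\to a
\end{equation}
where $a$ is complex extreme. If $q\in\calF_k$, then $qe_m^i$ vanishes at $a^j$ for $j<i$. So the extremal property of $e_{m+k}^i$ gives
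\begin{equation} \label{6.3}
\jap{e_{m+k}^i,q(A)e_m^i}=q(a^i)\,\gamma_m^i/\gamma_{m+k}^i
\end{equation}
Put
\[
r_m=\gamma_m^i/\gamma_{m+1}^i \qquad \varphi=M^{-1/2}\sum_{m=n}^{n+M-1}e_m^i
\]
By \eqref{6.3}, the $r_m$ are bounded, and
\[
\jap{\varphi,A\varphi}=\frac{a^i}M\sum_{m=n}^{n+M-2}r_m
\]
The left side is in $R$, and $a\in\partial R$. So the arithmetic mean of these $r_m$ is at most $1+o(1)$. Their product is $\gamma_n^i/\gamma_{n+M-1}^i\ge e^{-o(n)}$, so their geometric mean is at least $1-o(1)$. We now compare the two means, following \cite[Lemma~2.1]{CN}. The mean of $r_m-1-\log r_m\ge0$ tends to $0$, and therefore so does the mean of $\abs{r_m-1}$.

By \eqref{6.3}, $\jap{\varphi,A_j\varphi}\to a_j$ and $\jap{\varphi,A_jA_l\varphi}\to a_ja_l$. Proposition~\ref{P3.2}, applied to weak-$*$ limit states, gives $\norm{(F-F(E^a))\varphi}\to0$. Since $F$ commutes with each $\Pi_m$, this implies
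\begin{equation} \label{6.4}
\frac1M\sum_{m=n}^{n+M-1}\abs{\jap{e_m^i,Fe_m^i}-F(E^a)}\to0
\end{equation}

Now let $i(n)$ be random and uniform on $\{1,\dots,N\}$. By Skorokhod's representation theorem, we can arrange that $a^{i(n)}\to a$ almost surely, where $a$ has distribution $\lambda$. Since $\prod_i\gamma_n^i=e^{o(nN)}$ and each factor is at most $e^{o(n)}$, we have $n^{-1}\log\gamma_n^{i(n)}\to0$ in probability. So \eqref{6.2} holds almost surely along a further subsequence. Taking expectations in \eqref{6.4},
\[
\frac1M\sum_{m=n}^{n+M-1}\,\biggl|\frac1N\sum_{i=1}^N\jap{e_m^i,Fe_m^i}-\int F(E^a)\,d\lambda\biggr|\to0
\]
For these $m$, $h_m\le(1+C\delta)N$, so the inner average is within $C\delta\norm F$ of $\tau_m(F)$. Thus, along our subsequence,
\begin{equation} \label{6.5}
\limsup\frac1M\sum_{m=n}^{n+M-1}\,\biggl|\tau_m(F)-\int F(E^a)\,d\lambda\biggr|\le C\delta\norm F
\end{equation}

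The same configurations serve for every regular measure and every $\delta$. Normalized Lebesgue measure on $K$ is regular, by Markov's inequality, and Theorem~\ref{T1.1} applies to it. Using it in \eqref{6.5} and letting $\delta\to0$, we find that $\int F(E^a)\,d\lambda=\int F\,d\nu_K$. The original sequence of $n$'s was arbitrary, so \eqref{6.5} holds along all $n$, with this value of the integral. Cutting the integers into consecutive blocks $[n,n+\lfloor\delta n\rfloor)$ and letting $\delta\to0$, we obtain \eqref{1.9}.
\end{proof}

\section{Determinants and Fluctuations} \label{s7}

\begin{proof}[Proof of Theorem~\ref{T1.3}]
We use standard formulas for determinantal processes; see \cite{BD,BH}. The expectation of $e^{sL_n(f)}$ is $D_n(s)=\det(P_ne^{sf}P_n)$. The mean of $L_n(f)$ is $\tr(P_nf)$, and its variance is
\begin{align}
\Var_n(f;\mu)&=\norm{(1-P_n)fP_n}_2^2 \notag \\
&=\tfrac12\iint(f(x)-f(y))^2P_n(x,y)^2\,d\mu(x)\,d\mu(y) \label{7.1}
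\end{align}

Let $f$ be a polynomial and $F_k$ the part of $f(X)$ of degree $k$. Then $F_k(E)=\hat f_E(k)$ and
\[
\Var_n(f;\mu)=\sum_{k\ge1}\ \sum_{m=n-k+1}^nh_m\,\tau_m(F_k^*F_k)
\]
So for $\mu\in N(K)$,
\begin{equation} \label{7.2}
h_n^{-1}\Var_n(f;\mu)\to\sigma_K^2(f)
\end{equation}
By the double integral in \eqref{7.1},
\[
\Var_n(f;\mu)\le\norm{\nabla f}_\infty^2\sum_i\norm{A_i\Pi_n}_2^2\le C_Kh_n\norm{\nabla f}_\infty^2
\]
Also, $\sigma_K^2(f)\le C_K\norm{\nabla f}_\infty^2$. As polynomials are dense in $C^1(K)$, \eqref{7.2} extends to all $f\in C^1(K)$.

The second derivative of $\log D_n(s)$ is $v_n(s)=\Var_n(f;e^{sf}\mu)$, so
\begin{equation} \label{7.3}
\log D_n(s)-s\tr(P_nf)=\int_0^s(s-u)\,v_n(u)\,du
\end{equation}
After normalization, each $e^{uf}\mu$ satisfies the hypothesis of Theorem~\ref{T1.1}. So \eqref{7.2} and dominated convergence give \eqref{1.12}. For $d=1$, we have $h_n=1$, and \eqref{1.12} for the multiples of $f$ is the central limit theorem.

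Let $d\ge2$. Write $P$ for the projection onto $\calP_n$ in $L^2(e^{sf}\mu)$ and $Q=1-P$. The formula for the third cumulant reads
\[
v_n'(s)=\tr(PfQfQfP)-\tr(PfPfQfP)
\]
so $\abs{v_n'}\le2\norm f_\infty v_n$. Put $s=th_n^{-1/2}$, which tends to $0$. Then $v_n(u)=(1+o(1))v_n(0)$ for $\abs u\le\abs s$, and the right side of \eqref{7.3} tends to $\frac12t^2\sigma_K^2(f)$. This is convergence of the moment generating functions to that of the Gaussian.

If $\mu$ is regular, so is each $e^{uf}\mu$. By Theorem~\ref{T1.2} and the same arguments, the absolute values of the errors in \eqref{7.2} and \eqref{1.12} have Ces\`aro means tending to $0$. So both errors tend to $0$ along a set of density one, and for $d\ge2$, the last paragraph applies on that set. For $d=1$, choose one set of density one that works for all rational multiples of $f$.
\end{proof}

\end{document}
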